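\documentclass[11pt, a4paper, leqno]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{fact}[definition]{Fact}
\newtheorem{claim}[definition]{Claim}

\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bM}{\mathbb M}
\newcommand{\comp}{\mathrm{comp}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\cat}{{}^\frown}

\title{Compactness numbers below the first inaccessible cardinal}
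\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract.} Uncountable compactness numbers of logics usually turn out to be large cardinals. We show that this need not be so. From a supercompact cardinal we construct a model of GCH without inaccessible cardinals in which the logic with the quantifier ``there are at least $\aleph_2$ many'' has a compactness number. In fact, a singular cardinal $\kappa$ of that model is the compactness number of a class-sized logic containing every formula of $\bigcup_{\theta<\kappa}\cL_{\theta^+\theta^+}$ that is preserved by ultraproducts over $\omega$. In the same model, a graph of any size is $\aleph_1$-colourable as soon as its subgraphs of size ${<}\kappa$ are. In a second model, the analogous statement holds for countably many colours although there are no measurable cardinals. Hence compactness for countable chromatic number does not imply the existence of an $\omega_1$-strongly compact cardinal.
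\end{abstract}

\section{Introduction}

The \emph{compactness number} of a logic is the least cardinal $\kappa$ such that a theory of arbitrary size has a model whenever all its subsets of size ${<}\kappa$ do. For the standard logics that fail the Compactness Theorem, the existence of this number is a large cardinal axiom. Infinitary logics lead to strongly compact cardinals and their variants, and second-order logic leads to extendible cardinals \cite{Mag71}. Vop\v{e}nka's Principle holds iff every set-sized logic has a compactness number \cite{Mak85a}. Osinski and Wilson \cite{OW} recently extended this correspondence to class-sized logics, in which conjunctions and strings of quantifiers may have any length.

Is the correspondence a general law? That is, must there be large cardinals as soon as some logic has an uncountable compactness number? Makowsky and Shelah \cite{MS83} gave a partial answer: a regular logic with a compactness number yields a measurable cardinal, unless unions of increasing $\omega$-chains of its satisfiable theories are always satisfiable. The exception covers important logics. Under CH it includes $\cL(Q_2)$, first-order logic with the quantifier ``there are at least $\aleph_2$ many''. This logic is not compact, and a strongly compact cardinal is a compactness number for it. To our knowledge, no smaller kind of cardinal was known to be able to play this role, apart from weakenings of strong compactness that still imply the existence of a measurable cardinal.

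In this article we answer the question negatively. Starting from a supercompact cardinal, we obtain a model with the following properties (Theorem \ref{thm:main} and Corollary \ref{cor:main}).
\begin{itemize}
\item GCH holds and there are no inaccessible cardinals.
\item A cardinal $\kappa$ of cofinality $\omega$ is the compactness number of a class-sized logic. This logic contains every formula of $\bigcup_{\theta<\kappa}\cL_{\theta^+\theta^+}$ that is preserved by ultraproducts over $\omega$.
\item For infinite $\theta<\kappa$, the logic with the quantifier ``there are more than $\theta$ many'' has a compactness number iff $\cof(\theta)>\omega$.
\end{itemize}
The model also satisfies a de Bruijn--Erd\H{o}s theorem for $\aleph_1$ colours and graphs of all sizes. Countably many colours need a different construction. By the argument of de Bruijn and Erd\H{o}s \cite{dBE}, if $\kappa$ is $\omega_1$-strongly compact, then every graph whose subgraphs of size ${<}\kappa$ are countably chromatic is countably chromatic. We show that a cardinal with this property can exist when there are no measurable cardinals, and hence no $\omega_1$-strongly compact ones (Theorem \ref{thm:graphs}).

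Earlier results of this kind at small cardinals concern structures of particular sizes. Ben-David and Magidor \cite{BDM} obtained an indecomposable uniform ultrafilter on $\aleph_{\omega+1}$. Shelah \cite{Sh90} obtained compactness for $\aleph_n$ colours, $n\geq1$, for graphs of size $\aleph_{\omega+1}$, and Unger \cite{Ung} proved a version for $\aleph_{\omega_1+1}$; see \cite[Section 2.1]{LHR} for a survey. Jirattikansakul, Oren and Rinot \cite{JOR} produced such ultrafilters on the successors of all singular cardinals simultaneously. A compactness number requires one fixed bound that works for all larger sizes. The closest result of that form is the theorem of Magidor and Shelah \cite{MaS} that, consistently, almost freeness implies freeness from the first cardinal fixed point on. It concerns a specific property, whereas we obtain ultrafilters and hence compactness of a logic.

Our first model is a Prikry extension with interleaved collapses, a method that goes back to Magidor \cite{Mag77}; the use of a guiding generic is due to Woodin. The idea of forming an ultrafilter as a limit along the Prikry sequence is taken from \cite{BDM, Sh90}. What allows us to treat all sizes at once is that a Laver function determines where the collapses begin. In the image of the forcing under a $\lambda$-supercompactness embedding, we insert the critical point as the next Prikry point. The collapse above it is then $\lambda^+$-closed and has a generic in the ground model, and the collapse below it is controlled by the guiding generic.

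Section \ref{sec:prelim} fixes notation and background. Section \ref{sec:modulo} isolates the property of ultrafilters that we need, derives its model-theoretic consequences, and proves in ZFC that it cannot hold at a strong limit cardinal below the first cardinal fixed point. Section \ref{sec:main} constructs the model without inaccessible cardinals. Section \ref{sec:graphs} treats countable chromatic number and ends with the questions that we leave open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Logics}

For a limit cardinal $\kappa$, let $\cL_{<\kappa}=\bigcup_{\theta<\kappa}\cL_{\theta^+\theta^+}$. For an infinite cardinal $\theta$, let $\cL(\exists^{>\theta})$ be first-order logic with the quantifier ``there are more than $\theta$ many''. Thus $\cL(Q_2)=\cL(\exists^{>\aleph_1})$.

An ultrafilter $W$ on a set $I$ \emph{preserves} a formula $\varphi$ if, whenever $\mathcal A_x\models\varphi[a_x]$ for $W$-almost all $x\in I$, the ultraproduct $\prod_x\mathcal A_x/W$ satisfies $\varphi$ under the assignment induced by the assignments $a_x$.

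\begin{definition}
Let $\cK_\kappa$ consist of the formulas of $\cL_{<\kappa}$ that are preserved by all ultrafilters on $\omega$. The class-sized logic $\cK_\kappa(\wedge^\infty,\exists^\infty,\forall^\infty)$ is the closure of $\cK_\kappa$ under finite disjunctions, conjunctions of arbitrary sets of formulas, and existential and universal quantification over arbitrary sets of variables.
\end{definition}

The notation follows \cite{OW}. As there, the logic is not closed under negation.

\begin{lemma}\label{lem:card}
If $\theta<\kappa$ and $\theta^\omega=\theta$, then every formula of $\cL(\exists^{>\theta})$ is equivalent to a formula of $\cK_\kappa$.
\end{lemma}
\begin{proof}
The quantifier is expressible in $\cL_{\theta^{++}\theta^{++}}$. An ultraproduct over $\omega$ of sets of size ${\leq}\theta$ has size ${\leq}\theta^\omega=\theta$, and an ultraproduct of sets of size ${>}\theta$ has size ${>}\theta$. So the usual induction proves \L o\'s' Theorem for $\cL(\exists^{>\theta})$ and ultrafilters on $\omega$.
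\end{proof}

Fix an infinite cardinal $\theta$, a vocabulary of size ${\leq}\theta$ and an ordinal $\alpha<\theta^+$. Consider the Ehrenfeucht--Fra\"iss\'e game in which each move consists of at most $\theta$ elements, and in which the first player has to accompany the moves by a strictly decreasing sequence of ordinals below $\alpha$. Write $\mathcal A\equiv_\alpha\mathcal B$ if the second player has a winning strategy. The following is standard (cf.\ \cite{Dic}); item (2) is the downward L\"owenheim-Skolem Theorem applied to the sentences that define the $\equiv_\alpha$-classes.

\begin{fact}\label{fact:EF}
\begin{enumerate}
\item[(1)] If $\mathcal A\equiv_\alpha\mathcal B$, then $\mathcal A$ and $\mathcal B$ satisfy the same sentences of $\cL_{\theta^+\theta^+}$ of quantifier rank ${\leq}\alpha$.
\item[(2)] Every structure is $\equiv_\alpha$-equivalent to one of size at most $\beth_{\theta^+}$.
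\end{enumerate}
\end{fact}

\subsection{Properties of logics}

A theory is \emph{${<}\kappa$-satisfiable} if all its subsets of size ${<}\kappa$ have models. We call $\kappa$ \emph{a compactness number} of $\cL$ if every ${<}\kappa$-satisfiable $\cL$-theory has a model, and write $\comp(\cL)$ for the least such cardinal. Note that $\comp(\cL(\exists^{>\theta}))$, if it exists, is larger than $\theta^+$. This is witnessed by the theory
\[
\{\neg\exists^{>\theta}x\,(x=x)\}\cup\{c_\alpha\neq c_\beta\colon\alpha<\beta<\theta^+\}.\tag{$\ast$}
\]

\subsection{Large cardinal notions}

An ultrafilter on $\cP_\kappa X$, the set of subsets of $X$ of size ${<}\kappa$, is \emph{fine} if it contains $\{x\colon a\in x\}$ for every $a\in X$. A cardinal $\kappa$ is \emph{$\omega_1$-strongly compact} if every $\cP_\kappa X$ carries a countably complete fine ultrafilter \cite{BM}. This implies that there is a measurable cardinal ${\leq}\kappa$.

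If $\kappa$ is supercompact and $\lambda\geq\kappa$, a \emph{$\lambda$-supercompactness embedding} is the ultrapower $j\colon V\to M$ by a normal fine $\kappa$-complete ultrafilter on $\cP_\kappa\lambda$. It has critical point $\kappa$, and $j(\kappa)>\lambda$ and $M^\lambda\subseteq M$. Under GCH, $|j(\kappa)|=\lambda^+$ for regular $\lambda$.

\begin{fact}[Laver \cite{Lav}]\label{fact:Laver}
If $\kappa$ is supercompact, there is $\ell\colon\kappa\to\kappa$ such that for every cardinal $\lambda\geq\kappa$, some $\lambda$-supercompactness embedding $j$ satisfies $j(\ell)(\kappa)=\lambda$.
\end{fact}

GCH can be forced while preserving supercompact cardinals \cite{Men}, and cutting the universe off at a larger inaccessible cardinal preserves them as well. So the additional assumptions in Theorems \ref{thm:main} and \ref{thm:graphs} cost no consistency strength.

\section{Strong compactness modulo $\omega$}\label{sec:modulo}

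An ultrafilter is $\kappa$-complete iff every function into a cardinal ${<}\kappa$ is constant almost everywhere. We weaken this by allowing the function to depend on one fixed integer-valued parameter.

\begin{definition}
Let $\kappa$ be uncountable. An ultrafilter $W$ on $I$ is \emph{$\kappa$-complete modulo $\omega$} if there is $\nu\colon I\to\omega$ such that for all $\theta<\kappa$ and $f\colon I\to\theta$, there is $h\colon\omega\to\theta$ with $f=h\circ\nu$ $W$-almost everywhere. The cardinal $\kappa$ is \emph{strongly compact modulo $\omega$} if every $\cP_\kappa X$ carries a fine ultrafilter that is $\kappa$-complete modulo $\omega$.
\end{definition}

For such $W$ and infinite $\theta<\kappa$, we have $|\theta^I/W|\leq\theta^\omega$.

\subsection{Class-sized logics}

\begin{theorem}\label{thm:logic}
If $\kappa=\beth_\kappa$ is strongly compact modulo $\omega$, then
\[
\comp(\cK_\kappa(\wedge^\infty,\exists^\infty,\forall^\infty))=\kappa.
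\]
\end{theorem}
\begin{proof}
Let $W$ be an ultrafilter on $I$ that is $\kappa$-complete modulo $\omega$, witnessed by $\nu$, and let $D=\{Y\subseteq\omega\colon\nu^{-1}[Y]\in W\}$. We show that $W$ preserves every formula of the logic.

First let $\varphi\in\cK_\kappa$, say $\varphi\in\cL_{\theta^+\theta^+}$ with $\theta<\kappa$. Treating free variables as constants and taking reducts, we may assume that $\varphi$ is a sentence in a vocabulary of size ${\leq}\theta$. Let $\alpha<\theta^+$ be its quantifier rank, and suppose that $\mathcal A_x\models\varphi$ for almost all $x$. Put $\rho=\beth_{\theta^+}$, so that $2^\rho<\kappa$. By Fact \ref{fact:EF}, choose $\mathcal B_x\equiv_\alpha\mathcal A_x$ with universe contained in $\rho$. The second player can follow winning strategies in all coordinates simultaneously, and therefore
\[
\textstyle\prod_x\mathcal A_x/W\equiv_\alpha\prod_x\mathcal B_x/W.
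\]
There are at most $2^\rho$ possibilities for $\mathcal B_x$. So there are structures $\mathcal C_n$ with $\mathcal B_x=\mathcal C_{\nu(x)}$ for almost all $x$, and $\mathcal C_n\models\varphi$ for $D$-almost all $n$. The map $[h]_D\mapsto[h\circ\nu]_W$ embeds $\prod_n\mathcal C_n/D$ into $\prod_x\mathcal B_x/W$. It is onto, because each element of the latter is represented by a function into $\rho$. As $D$ preserves $\varphi$, all three ultraproducts satisfy $\varphi$.

The formulas preserved by $W$ are closed under the four operations, by the argument given in \cite{OW} for $\cL(\wedge^\infty,\exists^\infty,\forall^\infty)$. For conjunctions this is immediate. Of finitely many disjuncts, one holds almost everywhere. For existential quantifiers, choose witnesses in each coordinate. For universal quantifiers, choose representatives for the values of the quantified variables.

Now let $T$ be a ${<}\kappa$-satisfiable theory. For $x\in\cP_\kappa T$ choose $\mathcal A_x\models x$ in the vocabulary of $T$, and let $W$ be a fine ultrafilter on $\cP_\kappa T$ that is $\kappa$-complete modulo $\omega$. Each sentence of $T$ holds in almost all $\mathcal A_x$, and hence in their ultraproduct. So $\kappa$ is a compactness number. The cardinals $\theta$ with $\theta^\omega=\theta$ are unbounded in $\kappa$, so Lemma \ref{lem:card} and $(\ast)$ show that no smaller cardinal is one.
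\end{proof}

\subsection{Cardinality quantifiers and graphs}

For cardinality quantifiers, fine ultrafilters with small ultrapowers are also necessary.

\begin{proposition}\label{prop:converse}
Let $\kappa$ be a compactness number of $\cL(\exists^{>\theta})$. Then for every $\lambda\geq\kappa$ there is a fine ultrafilter $W$ on $I=\cP_\kappa\lambda$ with $|\theta^I/W|=\theta$. If $\theta^\omega>\theta$, then $\kappa$ is $\omega_1$-strongly compact.
\end{proposition}
\begin{proof}
Consider the structure with sorts $I$ and $\theta$, with symbols for all subsets of $I$ and all functions $I\to\theta$. Add to its $\cL(\exists^{>\theta})$-theory the sentences saying that a new constant $c$ lies in $\{x\colon\alpha\in x\}$, for $\alpha<\lambda$. The result is ${<}\kappa$-satisfiable, so it has a model. Let $W$ consist of the subsets of $I$ whose interpretation contains $c$. This is a fine ultrafilter, and $[f]_W\mapsto f(c)$ injects $\theta^I/W$ into the second sort, which has size at most $\theta$.

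If $W$ is not countably complete, there is $m\colon I\to\omega$ that exceeds each integer almost everywhere. The functions $x\mapsto a\upharpoonright m(x)$, for $a\in\theta^\omega$, then represent distinct elements of $(\theta^{<\omega})^I/W$. Hence $\theta^\omega\leq\theta$.
\end{proof}

In particular, some large cardinal assumption is needed for our results. If $\lambda>\kappa$ is a singular strong limit cardinal of cofinality ${\geq}\kappa$, then the above $W$ is a uniform non-regular ultrafilter on a set of size $\lambda$. By Donder \cite{Don}, this yields an inner model with a measurable cardinal.

\begin{proposition}\label{prop:colour}
Let $\kappa$ be strongly compact modulo $\omega$ and let $\theta<\kappa$ be infinite. If all subgraphs of size ${<}\kappa$ of a graph are $\theta$-colourable, then the graph is $\theta^\omega$-colourable.
\end{proposition}
\begin{proof}
Let $X$ be the set of vertices and let $W$ be a fine ultrafilter on $I=\cP_\kappa X$ that is $\kappa$-complete modulo $\omega$. Choose proper colourings $c_x\colon x\to\theta$. Then $v\mapsto[x\mapsto c_x(v)]_W$ is a proper colouring with values in $\theta^I/W$.
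\end{proof}

\subsection{A lower bound}

The next result shows that a cardinal such as $\aleph_\omega$ cannot be strongly compact modulo $\omega$ under GCH. The first half of the proof is the usual construction of exact upper bounds from pcf theory.

\begin{proposition}\label{prop:lower}
If a strong limit cardinal $\kappa$ is strongly compact modulo $\omega$, then $\kappa=\aleph_\kappa$.
\end{proposition}
\begin{proof}
Let $\lambda>\kappa$, and let $W$ be a fine ultrafilter on $I=\cP_\kappa\lambda$ that is $\kappa$-complete modulo $\omega$, witnessed by $\nu$. We compare ordinal-valued functions on $I$ modulo $W$. Put $\mathfrak c=2^\omega$.

There is no strictly decreasing sequence $(f_\xi\colon\xi<\mathfrak c^+)$. Indeed, the relation $\{(\xi,\eta)\colon f_\xi(x)>f_\eta(x)\}$ takes fewer than $\kappa$ values as $x$ varies, so it depends only on $\nu(x)$ on some $Y\in W$. Choose one point of $Y$ for each value of $\nu$ on $Y$. For any $\xi<\eta$, one of these countably many points $x$ has $f_\xi(x)>f_\eta(x)$. The Erd\H{o}s--Rado Theorem then gives an infinite decreasing sequence of ordinals.

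Let $\chi\in(\kappa,\lambda)$ be regular, and let $\Gamma$ be the class of functions that lie above all constants $\alpha<\chi$. Any family $\{f_\xi\colon\xi<\mathfrak c\}\subseteq\Gamma$ has a lower bound in $\Gamma$. To see this, let $g_\alpha(x)$ be the least element ${\geq}\alpha$ of $\{f_\xi(x)\colon\xi<\mathfrak c\}$, which exists almost everywhere. Since $|\mathfrak c^I/W|=\mathfrak c$, unboundedly many $g_\alpha$ are equal modulo $W$, and their common value is the required bound. By the previous paragraph, $\Gamma$ therefore has a least element $\delta_\chi$.

The constants below $\chi$ are cofinal below $\delta_\chi$, so $\prod_x\cof(\delta_\chi(x))/W$ has cofinality $\chi$. Thus the functions $x\mapsto\cof(\delta_\chi(x))$ are pairwise distinct modulo $W$. By fineness, $x\mapsto\sup(x\cap\delta_\chi(x))$ belongs to $\Gamma$, so it equals $\delta_\chi$. Hence $\cof(\delta_\chi(x))<\kappa$ almost everywhere. If there were fewer than $\kappa$ cardinals below $\kappa$, there would be at most $\kappa^\omega$ such functions modulo $W$. This is a contradiction for sufficiently large $\lambda$.
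\end{proof}

\section{A model without inaccessible cardinals}\label{sec:main}

\subsection{Statement of the main results}

\begin{theorem}\label{thm:main}
Assume GCH, that $\kappa$ is supercompact, and that no cardinal above $\kappa$ is inaccessible. Then there is a forcing extension in which:
\begin{enumerate}
\item[(1)] GCH holds and there are no inaccessible cardinals.
\item[(2)] $\kappa=\beth_\kappa$ and $\cof(\kappa)=\omega$.
\item[(3)] $\kappa$ is strongly compact modulo $\omega$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
The following hold in this extension.
\begin{enumerate}
\item[(1)] $\comp(\cK_\kappa(\wedge^\infty,\exists^\infty,\forall^\infty))=\kappa$.
\item[(2)] For infinite $\theta<\kappa$, the logic $\cL(\exists^{>\theta})$ has a compactness number iff $\cof(\theta)>\omega$. In particular, $\cL(Q_2)$ has one.
\item[(3)] If $\theta<\kappa$ and $\cof(\theta)>\omega$, then every graph of chromatic number ${>}\theta$ has a subgraph of size ${<}\kappa$ and chromatic number ${>}\theta$.
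\item[(4)] Every regular $\lambda>\kappa$ carries a uniform ultrafilter that is $\theta$-indecomposable for all uncountable $\theta<\kappa$. That is, every function $\lambda\to\theta$ takes fewer than $\theta$ values on some set in the ultrafilter.
\end{enumerate}
\end{corollary}
\begin{proof}
Under GCH, $\theta^\omega=\theta$ iff $\cof(\theta)>\omega$. So (1)--(3) follow from Theorem \ref{thm:logic}, Lemma \ref{lem:card}, and Propositions \ref{prop:converse} and \ref{prop:colour}. For (4), project a fine ultrafilter on $\cP_\kappa\lambda$ that is $\kappa$-complete modulo $\omega$ along $x\mapsto\sup x$.
\end{proof}

\subsection{Proof of the main theorem}

\subsubsection{The forcing}

Let $\ell$ be as in Fact \ref{fact:Laver}. Call $\beta$ \emph{suitable for $\alpha$} if $\beta$ is a regular cardinal above $\alpha^{+\alpha}$ and $(\alpha,\beta]$ contains no inaccessible cardinal. For inaccessible $\alpha<\kappa$, replace $\ell(\alpha)$ by $\alpha^{+\alpha+1}$ if it is not suitable for $\alpha$. Also put $\ell(0)=\omega$. Every regular $\lambda>\kappa^{+\kappa}$ is suitable for $\kappa$, both in $V$ and in the target of a $\lambda$-supercompactness embedding. So for each such $\lambda$ there still is a $\lambda$-supercompactness embedding $j$ with $j(\ell)(\kappa)=\lambda$. Fix a normal measure $U$ on $\kappa$ which equals $\{X\subseteq\kappa\colon\kappa\in j(X)\}$ for such embeddings $j$ for a proper class $\Lambda$ of $\lambda$.

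For $\alpha<\beta\leq\kappa$, with $\beta$ inaccessible and $\alpha$ inaccessible or $0$, let
\[
\bC(\alpha,\beta)=\Col(\ell(\alpha)^+,{<}\beta).
\]
This poset is $\ell(\alpha)^+$-directed closed, and $\bC(\alpha,\beta)=\bC(\alpha,\kappa)\cap V_\beta$. In the ultrapower $M_U$, the function $\alpha\mapsto\bC(\alpha,\kappa)$ represents a poset that is $\kappa^+$-closed in $V$ and has $\kappa^+$ maximal antichains in $M_U$. So we can fix a filter $K\in V$ on it that is generic over $M_U$.

A \emph{stem of length $n$} is a sequence $s=(c_0,\alpha_1,c_1,\dots,\alpha_n,c_n)$, where $\alpha_1<\dots<\alpha_n<\kappa$ are inaccessible and $c_i\in\bC(\alpha_i,\alpha_{i+1})$. Here $\alpha_0=0$ and $\alpha_{n+1}=\kappa$. For $m\leq n$, the stem $(c_0,\dots,\alpha_m,c_m)$ is denoted by $s\upharpoonright m$. We write $t\leq s$ if $t$ has the same ordinals $\alpha_i$ as $s$ and each collapse condition of $t$ extends the corresponding one of $s$. If $\alpha<\kappa$ is inaccessible, $s\in V_\alpha$ and $c\in\bC(\alpha,\kappa)$, then $s\cat(\alpha,c)$ is a stem.

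An \emph{upper part} is a function $C$ on a set in $U$ consisting of inaccessible cardinals, such that $C(\alpha)\in\bC(\alpha,\kappa)$ and $[C]_U\in K$. We write $C'\leq C$ if $\dom(C')\subseteq\dom(C)$ and $C'(\alpha)\leq C(\alpha)$ for all $\alpha\in\dom(C')$. Let $C_\emptyset$ be the weakest upper part.

\begin{definition}
The conditions of $\bP$ are the pairs $(s,C)$ of a stem and an upper part. If $s$ has length $n$, then $(t,C')\leq(s,C)$ iff $t$ has length ${\geq}n$, $t\upharpoonright n\leq s$, $C'\leq C$, and each further pair $(\alpha_i,c_i)$ of $t$, for $i>n$, satisfies $\alpha_i\in\dom(C)$ and $c_i\leq C(\alpha_i)$. The extension is \emph{direct} if $t$ has length $n$.
\end{definition}

The analysis of $\bP$ follows the familiar pattern for Prikry forcing with collapses. We give the proofs because our collapses differ from the usual ones.

\begin{lemma}\label{lem:upper}
\begin{enumerate}
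\item[(1)] If $D_\alpha\subseteq\bC(\alpha,\kappa)$ is dense for each inaccessible $\alpha<\kappa$, then some upper part $C$ has $C(\alpha)\in D_\alpha$ for all $\alpha\in\dom(C)$.
\item[(2)] Fewer than $\kappa$ many upper parts have a common extension.
\item[(3)] Given upper parts $C_t$ indexed by stems, there is a \emph{diagonal lower bound}: an upper part $C$ such that $\alpha\in\dom(C_t)$ and $C(\alpha)\leq C_t(\alpha)$ whenever $\alpha\in\dom(C)$ and $t\in V_\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) is the genericity of $K$. A subset of $K$ of size ${\leq}\kappa$ belongs to $M_U$. Its union is a condition, and lies in $K$ by genericity. Take an upper part representing this union and shrink its domain, using the $\kappa$-completeness of $U$ for (2) and its normality for (3).
\end{proof}

In particular, conditions with the same stem are compatible. So $\bP$ has the $\kappa^+$-chain condition. It has size $\kappa^+$.

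\begin{lemma}\label{lem:prikry}
For every sentence $\varphi$ of the forcing language, every condition $(s,C)$ has a direct extension that decides $\varphi$.
\end{lemma}
\begin{proof}
Call a stem $t$ \emph{positive} if some $(t,C_t)$ forces $\varphi$, and \emph{negative} if some $(t,C_t)$ forces $\neg\varphi$. No stem is both, and both properties pass to stems $t'\leq t$. Let $C^1\leq C$ be a diagonal lower bound of these witnesses. Every extension of $(t,C^1)$ is compatible with $(t,C_t)$. So $(t,C^1)$ decides $\varphi$ whenever $t$ is positive or negative.

By Lemma \ref{lem:upper}(1) and since $U$ is an ultrafilter, each stem $t$ has an upper part $E_t$ such that one of the following holds for all $\alpha\in\dom(E_t)$ simultaneously.
\begin{enumerate}
\item[(a)] $t\cat(\alpha,E_t(\alpha))$ is positive.
\item[(b)] $t\cat(\alpha,E_t(\alpha))$ is negative.
\item[(c)] There is no $c\leq E_t(\alpha)$ for which $t\cat(\alpha,c)$ is positive or negative.
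\end{enumerate}
Let $C^2\leq C^1$ be a diagonal lower bound of the $E_t$. Choose $(u,C')\leq(s,C^2)$ deciding $\varphi$, with $u$ as short as possible. By symmetry, assume that it forces $\varphi$.

Suppose that $u$ is longer than $s$, say $u=t\cat(\alpha,c)$. Then $c\leq E_t(\alpha)$, so (a) holds for $t$. Every extension of $(t,C^2)$ with a longer stem lies below $(t\cat(\beta,E_t(\beta)),C^1)$ for some $\beta\in\dom(E_t)$, and therefore forces $\varphi$. These extensions are dense below $(t,C^2)$. So $(t,C^2)$ forces $\varphi$ and extends $(s,C^2)$, which contradicts the choice of $u$.
\end{proof}

Let $G$ be $\bP$-generic over $V$. It determines an increasing sequence $(\kappa_n\colon n\geq1)$ cofinal in $\kappa$. With $\kappa_0=0$, it also determines filters $H_n\subseteq\bC(\kappa_n,\kappa_{n+1})$ such that each product $H_0\times\dots\times H_{m-1}$ is generic over $V$.

\begin{lemma}\label{lem:reduce}
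\begin{enumerate}
\item[(1)] For $m\geq1$, every subset of $\ell(\kappa_m)$ in $V[G]$ belongs to $V[H_0\times\dots\times H_{m-1}]$.
\item[(2)] If $p$ has a stem of length $n\geq1$ with last ordinal $\alpha_n$, and $\dot\xi$ is a name for an ordinal below $\ell(\alpha_n)$, then some direct extension of $p$ decides the value of $\dot\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p$ have a stem with ordinals $\alpha_1,\dots,\alpha_n$, let $1\leq m\leq n$, and let $\varphi_\eta$, for $\eta<\ell(\alpha_m)$, be sentences. The poset $\mathbb L=\prod_{i<m}\bC(\alpha_i,\alpha_{i+1})$ has size $\alpha_m$. For a direct extension $q$ of $p$ and $l\in\mathbb L$, let $q[l]$ result from $q$ by replacing its first $m$ collapse conditions by $l$.

We build a decreasing sequence of direct extensions of $p$, of length $\ell(\alpha_m)$, leaving the first $m$ collapse conditions unchanged. Each step handles one pair $(l,\eta)$: if $q$ is the current condition, apply Lemma \ref{lem:prikry} to $q[l]$ and $\varphi_\eta$, and keep the changes made outside $\mathbb L$. Lower bounds exist at limit steps and at the end, by Lemma \ref{lem:upper}(2) and because the remaining collapses are $\ell(\alpha_m)^+$-closed. For the final condition $q$ and each $\eta$, the set of $l$ such that $q[l]$ decides $\varphi_\eta$ is dense in $\mathbb L$.

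So in an extension by a generic filter containing $q$, the truth values of all $\varphi_\eta$ can be computed from the induced generic on $\mathbb L$. This gives (1) by density. For (2), take $m=n$ and let $\varphi_\eta$ be ``$\dot\xi=\eta$''. In such an extension one $\varphi_\eta$ is true, and it is forced by a direct extension of $q$ of the form $q[l]$.
\end{proof}

We can now verify items (1) and (2) of Theorem \ref{thm:main}. By Lemma \ref{lem:reduce}(1) and the standard properties of finite products of L\'evy collapses, GCH holds below $\kappa$ in $V[G]$. Moreover, the infinite cardinals below $\kappa$ are $\omega$, $\omega_1$, and the $V$-cardinals in the intervals $[\kappa_n,\ell(\kappa_n)^+]$ for $n\geq1$. The $n$th interval contains at least $\kappa_n$ cardinals, so $\kappa=\beth_\kappa$. By the chain condition and the size of $\bP$, cardinals above $\kappa$ are preserved and GCH holds from $\kappa$ on.

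An inaccessible cardinal of $V[G]$ would be inaccessible in $V$. But $\kappa$ is now singular, each $\kappa_n$ is a successor cardinal, and neither $(\kappa_n,\ell(\kappa_n)^+]$ nor the class of cardinals above $\kappa$ contains an inaccessible cardinal of $V$. So there is none.

\subsubsection{Main proof}

It remains to prove item (3). Fine ultrafilters that are $\kappa$-complete modulo $\omega$ project from $\cP_\kappa\lambda$ to $\cP_\kappa X$ whenever $|X|\leq\lambda$. So it suffices to construct one on $\cP_\kappa\lambda$ for each $\lambda\in\Lambda$. Fix such a $\lambda$ and a $\lambda$-supercompactness embedding $j\colon V\to M$ in $V$ with $j(\ell)(\kappa)=\lambda$ from which $U$ is derived. Put $I=(\cP_\kappa\lambda)^V$ and $\sigma=j[\lambda]$, so that $\sigma\in j(I)$.

The cardinal $\kappa$ is inaccessible in $M$. So if $s$ is a stem of $\bP$ and $d$ belongs to
\[
\mathbb D=\Col(\lambda^+,{<}j(\kappa))^M,
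\]
then $s\cat(\kappa,d)$ is a stem of $j(\bP)$.

For each upper part $C$ we have $j(C)(\kappa)\in\mathbb D$. These conditions form a directed set of size at most $2^\kappa\leq\lambda$, which therefore belongs to $M$ and has a lower bound in $\mathbb D$. The poset $\mathbb D$ is $\lambda^+$-closed in $V$, and it has $|j(\kappa)|=\lambda^+$ maximal antichains in $M$. Hence there is a filter $K^*\subseteq\mathbb D$ in $V$ that is generic over $M$ and contains $j(C)(\kappa)$ for every upper part $C$.

\begin{definition}
Let $s$ be a stem of $\bP$ and $\varphi$ a sentence of the forcing language of $j(\bP)$ in $M$. We write $s\Vdash^*\varphi$ if there are $d\in K^*$ and an upper part $E$ of $j(\bP)$ such that $(s\cat(\kappa,d),E)$ forces $\varphi$ over $M$. We say that $s$ \emph{settles} a name $\dot\xi$ if $s\Vdash^*\dot\xi=\eta$ for some ordinal $\eta$.
\end{definition}

This relation is defined in $V$. If $s\Vdash^*\varphi$ and $t\leq s$, then $t\Vdash^*\varphi$. For fixed $s$, any two conditions as in the definition have a common extension of the same form.

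\begin{claim}\label{cl:transfer}
If $(s,C)\Vdash\psi(\dot x_1,\dots,\dot x_k)$, then $s\Vdash^*\psi(j(\dot x_1),\dots,j(\dot x_k))$.
\end{claim}
\begin{proof}
By elementarity, $(s,j(C))$ forces the latter sentence. Since $\dom(C)\in U$, we have $\kappa\in\dom(j(C))$. So $(s\cat(\kappa,j(C)(\kappa)),j(C))$ extends $(s,j(C))$, and $j(C)(\kappa)\in K^*$.
\end{proof}

In $V[G]$, let $S_n$ be the set of stems $s$ of length $n$ with $(s,C_\emptyset)\in G$. Any two members of $S_n$ have a common extension in $S_n$: take a sufficiently long condition in $G$ below both and restrict its stem to length $n$. Write $n\Vdash^*\varphi$ if $s\Vdash^*\varphi$ for some $s\in S_n$. By the above, for each $n$, the set of $\varphi$ with $n\Vdash^*\varphi$ is consistent and closed under finite conjunctions and under implications forced in $j(\bP)$.

\begin{claim}\label{cl:true}
If $\psi(\dot x_1^G,\dots,\dot x_k^G)$ holds in $V[G]$, then $n\Vdash^*\psi(j(\dot x_1),\dots,j(\dot x_k))$ for all sufficiently large $n$.
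\end{claim}
\begin{proof}
Let $(s,C)\in G$ force the statement, and let $n$ be at least the length of $s$. Choose $(u,C')\in G$ below $(s,C)$ with $u$ of length ${\geq}n$. Then $u\upharpoonright n\in S_n$ and $(u\upharpoonright n,C)\leq(s,C)$. Now apply Claim \ref{cl:transfer}.
\end{proof}

\begin{claim}\label{cl:settle}
Let $\dot\xi\in M$ be a $j(\bP)$-name for an ordinal below $\kappa$. Then for all sufficiently large $n$, some member of $S_n$ settles $\dot\xi$.
\end{claim}
\begin{proof}
We first show that every stem $s$ has an extension $t\leq s$ that settles $\dot\xi$. Apply Lemma \ref{lem:reduce}(2) in $M$ to conditions with stem $s\cat(\kappa,d)$. This is possible because $j(\ell)(\kappa)=\lambda>\kappa$. It shows that for densely many $d\in\mathbb D$ there are $t\leq s$ and $E$ such that $(t\cat(\kappa,d),E)$ decides the value of $\dot\xi$. The set of these $d$ belongs to $M$, so it meets $K^*$.

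Now work in $V$. For inaccessible $\alpha<\kappa$ and a stem $t\in V_\alpha$, let $D_{t,\alpha}$ be the set of $c\in\bC(\alpha,\kappa)$ such that $t'\cat(\alpha,c)$ settles $\dot\xi$ for some $t'\leq t$ in $V_\alpha$. This set is open, and it is dense by the first paragraph. There are only $\alpha$ many such $t$, and $\bC(\alpha,\kappa)$ is $\alpha^+$-closed. So $D_\alpha=\bigcap_{t\in V_\alpha}D_{t,\alpha}$ is dense and open. By Lemma \ref{lem:upper}, there is an upper part $C^*$ with $C^*(\alpha)\in D_\alpha$ for all $\alpha\in\dom(C^*)$, and the conditions $(s,C)$ with $C\leq C^*$ are dense. Fix such a condition $p=(s,C)$ in $G$.

Let $n$ be larger than the length of $s$. Consider any $(u,C')\leq p$ with $u$ of length ${\geq}n$, and write $u\upharpoonright n=t\cat(\alpha,c)$. Then $c\leq C^*(\alpha)$, so $c\in D_{t,\alpha}$. Hence we can strengthen the part $t$ of $u$ so that $u\upharpoonright n$ settles $\dot\xi$. The conditions whose stem restricted to $n$ settles $\dot\xi$ are therefore dense below $p$, and one of them belongs to $G$.
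\end{proof}

In $V[G]$, fix a non-principal ultrafilter $D$ on $\omega$. For $X\subseteq I$ with a name $\dot X\in V$, let
\[
X\in W\quad\text{iff}\quad\{n\colon n\Vdash^*\sigma\in j(\dot X)\}\in D.
\]
By Claim \ref{cl:true}, equalities and inclusions between Boolean combinations of subsets of $I$ transfer to the $j$-images of their names, for all large $n$. So the definition does not depend on the name, and $W$ is a proper filter. Claim \ref{cl:settle}, applied to the truth value of ``$\sigma\in j(\dot X)$'', shows that $W$ is an ultrafilter. It is fine because $j(\alpha)\in\sigma$ for all $\alpha<\lambda$. Since $I$ is a subset of $(\cP_\kappa\lambda)^{V[G]}$, we may regard $W$ as an ultrafilter on the latter set.

Define $\nu\colon I\to\omega$ by
\[
\nu(x)=|x\cap\{\kappa_m\colon m\geq1\}|.
\]
This number is finite, since $x\cap\kappa$ is bounded in $\kappa$ for $x\in I$. Let $\dot\nu$ be the canonical name for $\nu$. Suppose that $s$ has length $n$. A condition with stem $s\cat(\kappa,d)$ forces that the first $n$ Prikry points lie below $\kappa$ and that all others lie in $[\kappa,j(\kappa))$. As $\sigma\cap j(\kappa)=\kappa$, we get
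\[
s\Vdash^*j(\dot\nu)(\sigma)=n.\tag{$\dagger$}
\]

\begin{claim}
The function $\nu$ witnesses that $W$ is $\kappa$-complete modulo $\omega$.
\end{claim}
\begin{proof}
Let $\theta<\kappa$ and $f\colon I\to\theta$, and take a name $\dot f$ that is forced to be a function from $I$ to $\theta$. Then $j(\dot f)(\sigma)$ is a name for an ordinal below $j(\theta)=\theta$. Let $h(n)$ be the unique $\eta$ with $n\Vdash^*j(\dot f)(\sigma)=\eta$ if there is one, and $0$ otherwise. Let $\dot h\in V$ be the canonical name for the function $h\colon\omega\to\theta$ defined in this way from the generic filter.

By Claim \ref{cl:settle}, for all large $n$ there are $s\in S_n$ and $\eta<\theta$ with
\[
s\Vdash^*j(\dot f)(\sigma)=\eta.
\]
The condition $(s,C_\emptyset)$ forces that $s\in S_n$, so it forces $\dot h(n)=\eta$. Since $j$ fixes $n$ and $\eta$, Claim \ref{cl:transfer} gives $s\Vdash^*j(\dot h)(n)=\eta$. Together with $(\dagger)$, this yields
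\[
s\Vdash^*j(\dot f)(\sigma)=j(\dot h)\bigl(j(\dot\nu)(\sigma)\bigr).
\]
Hence $\{x\in I\colon f(x)=h(\nu(x))\}\in W$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.\hfill$\square$

\section{Countable chromatic number without measurable cardinals}\label{sec:graphs}

By Proposition \ref{prop:converse}, a compactness number of $\cL(\exists^{>\omega})$ is $\omega_1$-strongly compact. A graph is countably chromatic iff the theory saying that the universe is countable and that adjacent vertices name distinct elements has a model. We show that compactness for these particular theories does not need a measurable cardinal.

\begin{theorem}\label{thm:graphs}
Assume GCH. Let $\mu$ be the least measurable cardinal, let $(\kappa_i\colon i<\mu)$ be an increasing sequence of supercompact cardinals with supremum $\kappa$, and suppose that no cardinal above $\kappa$ is inaccessible. Then there is a forcing extension in which:
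\begin{enumerate}
\item[(1)] There are no measurable cardinals.
\item[(2)] Every graph all of whose subgraphs of size ${<}\kappa$ are countably chromatic is countably chromatic.
\end{enumerate}
\end{theorem}

We first make $\kappa$ an $\omega_1$-strongly compact cardinal whose ultrapowers are small, with $\mu$ as the only measurable cardinal. Here we adapt Magidor's argument for preserving strong compactness \cite{Mag76}. Models in which the least $\omega_1$-strongly compact cardinal is singular were first obtained by Bagaria and Magidor \cite{BM}; see also \cite{YY}. We then add Cohen reals and lift the embeddings generically, as in the reflection arguments of \cite{DTW}.

Let $\bM$ be Magidor's full support iteration of Prikry forcing over the measurable cardinals in $(\mu,\kappa)$, and let $\bM_\alpha$ be its part below $\alpha$. A condition assigns to each of these cardinals a finite stem and a name for a set of measure one, and only finitely many stems are non-empty. Call a condition \emph{pure above $\alpha$} if its stems at all coordinates ${\geq}\alpha$ are empty.

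\begin{fact}[Magidor \cite{Mag76}; cf.\ {\cite[Section 6.1]{Git}}]\label{fact:iteration}
Let $\alpha\in(\mu,\kappa)$ be inaccessible.
\begin{enumerate}
\item[(1)] $\bM$ preserves cardinals and adds no subsets of $\mu^+$. No cardinal in $(\mu,\kappa)$ is measurable in the extension.
\item[(2)] If $q_0$ and $q_1$ are pure above $\alpha$ and $r\in\bM_\alpha$ extends both $q_0\upharpoonright\alpha$ and $q_1\upharpoonright\alpha$, then they have a common extension $q$ that is pure above $\alpha$ and satisfies $q\upharpoonright\alpha=r$.
\item[(3)] If $\theta<\alpha$ and $\dot\xi$ is a name for an ordinal below $\theta$, then there are an $\bM_\alpha$-name $\dot\eta$ and a condition $q$ that forces $\dot\xi=\dot\eta$, is pure above $\alpha$, and is trivial below $\alpha$.
\end{enumerate}
\end{fact}

Let $G$ be $\bM$-generic over $V$ and put $\theta=\mu^+$. In $V[G]$, the cardinal $\mu$ is the only measurable one, and $\theta^\mu=\theta$.

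\begin{lemma}\label{lem:small}
In $V[G]$, for every regular $\lambda>\kappa$ there is a countably complete fine ultrafilter $W$ on $\cP_\kappa\lambda$ whose ultrapower embedding satisfies $|j_W(\theta)|=\theta$.
\end{lemma}
\begin{proof}
In $V$, fix a measure $D$ on $\mu$, and for $i<\mu$ fix a $\lambda$-supercompactness embedding $j_i$ with critical point $\kappa_i$. Put $I=(\cP_\kappa\lambda)^V$ and $\sigma_i=j_i[\lambda]\in j_i(I)$. The part of $j_i(\bM)$ below $\kappa_i$ is $\bM_{\kappa_i}$. Let $F_i$ be the set of $q\in j_i(\bM)$ that are pure above $\kappa_i$ and whose restriction to $\kappa_i$ lies in the generic induced by $G$ on $\bM_{\kappa_i}$. Fact \ref{fact:iteration}, applied in the target of $j_i$, shows that $F_i$ is directed, and that every name for an ordinal below $\theta$ is decided by a member of $F_i$.

If $p\in G$, then $j_i(p)\in F_i$ for all sufficiently large $i$. Indeed, the finitely many coordinates where $p$ has a non-empty stem lie below $\kappa_i$ for large $i$. For these $i$, the condition $j_i(p)$ is pure above $\kappa_i$ and agrees with $p$ below $\kappa_i$.

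For $f\colon I\to\theta$ in $V[G]$, choose a name $\dot f$ for it that is forced to be such a function. Let $v_f(i)<\theta$ be the value that members of $F_i$ force for $j_i(\dot f)(\sigma_i)$. By the previous paragraph, a different name changes $v_f$ only on a bounded subset of $\mu$. For the same reason, any pointwise Boolean relation between characteristic functions holds between their associated functions on a tail of $\mu$. The measure $D$ is still a measure in $V[G]$. So
\[
W=\{X\subseteq I\colon v_{\chi_X}(i)=1\text{ for $D$-almost all }i\}
\]
is an ultrafilter, where $\chi_X$ is the characteristic function of $X$. It is fine, since $j_i(\alpha)\in\sigma_i$ for all $\alpha<\lambda$.

For $f,g\colon I\to\theta$ and $X=\{x\colon f(x)=g(x)\}$, we likewise have $v_{\chi_X}(i)=1$ iff $v_f(i)=v_g(i)$, for all large $i$. So $[f]_W\mapsto[v_f]_D$ is an injection of $\theta^I/W$ into $\theta^\mu/D$, and it fixes the constants. Hence $|\theta^I/W|=\theta$. If $f$ takes values in $\omega$, then so does $v_f$ on a tail. Then $v_f$ is constant modulo $D$, and so $f$ is constant modulo $W$. Thus $W$ is countably complete.
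\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Let $H$ be generic over $V[G]$ for $\Add(\omega,\theta)$. In $V[G][H]$ we have $2^\omega\geq\theta>\mu$, so no cardinal ${\leq}\theta$ is measurable. By the L\'evy--Solovay Theorem \cite{LS}, no larger cardinal is measurable either. This gives (1).

For (2), let $\mathcal X\in V[G][H]$ be a graph whose subgraphs of size ${<}\kappa$ are countably chromatic. Adding isolated vertices, we may assume that its set of vertices is a regular cardinal $\lambda>\kappa$. Take $W$ from Lemma \ref{lem:small}, and let $j\colon V[G]\to N$ be its ultrapower embedding. By fineness, $s=[\mathrm{id}]_W$ contains $j[\lambda]$, and it has size ${<}j(\kappa)$ in $N$.

The poset $j(\Add(\omega,\theta))=\Add(\omega,j(\theta))$ is the product of a copy of $\Add(\omega,\theta)$, on the coordinates $j[\theta]$, with
\[
\mathbb Q=\Add(\omega,j(\theta)\setminus j[\theta]).
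\]
If $H'$ is $\mathbb Q$-generic over $V[G][H]$, then $j$ therefore lifts to an elementary embedding of $V[G][H]$ into $N[j[H]\times H']$. By elementarity, the subgraph of $j(\mathcal X)$ on $s$ is countably chromatic there. Pulling a colouring back along $j$ gives a proper colouring of $\mathcal X$ in $V[G][H][H']$. As $H'$ was arbitrary, there is a $\mathbb Q$-name $\dot c\in V[G][H]$ that is forced to be a proper colouring $\lambda\to\omega$ of $\mathcal X$.

In $V[G][H]$, the poset $\mathbb Q$ has at most $\theta\leq2^\omega$ coordinates. By the Hewitt--Marczewski--Pondiczery Theorem, it is thus the union of countably many sets $Q_m$ of pairwise compatible conditions. For each vertex $v$, choose a pair $(m,n)$ such that some member of $Q_m$ forces $\dot c(v)=n$. If two vertices receive the same pair, then one condition forces that $\dot c$ gives them the same colour, so they are not adjacent. Hence $\mathcal X$ is countably chromatic in $V[G][H]$.
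\end{proof}

Several questions remain open. Corollary \ref{cor:main} only covers the quantifiers $\exists^{>\theta}$ with $\theta<\kappa$. We do not know whether $\cL(\exists^{>\theta})$ can have a compactness number for every $\theta$ with $\theta^\omega=\theta$ when there are no measurable cardinals. Nor do we know whether the bound of Proposition \ref{prop:lower} is attained, that is, whether the first cardinal fixed point can be strongly compact modulo $\omega$. Finally, we have not determined the exact consistency strength of the existence of $\comp(\cL(Q_2))$.

\end{document}
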